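\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\setm}{\setminus}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Interior barriers and nonuniqueness\\ for the normalized $p$-Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract}.
We show that the Dirichlet problem for the normalized $p$-Poisson equation
$\Delta_p^Nu=f$ can have uncountably many viscosity solutions.
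This happens for every $p\ne2$, in every bounded Lipschitz domain of dimension
$n\ge2$ and for all continuous boundary data, with a smooth compactly supported $f$.
Peres, Schramm, Sheffield and Wilson
(\emph{J. Amer.\ Math.\ Soc.} {\bf 22} (2009), 167--210)
found nonuniqueness for $p=\infty$.
More generally, we prove that a homogeneous quasilinear elliptic operator has
the uniqueness property if and only if it is in divergence form, and that
$|\nabla u|^\gamma F(D^2u)$, with $F$ homogeneous and uniformly elliptic,
has it if and only if $\gamma=0$.
The counterexamples come from a barrier at an interior point, obtained by
repeating one estimate on infinitely many scales.

\bigskip\noindent
\emph{Key words and phrases}:
barrier, comparison principle, degenerate fully nonlinear equation,
divergence form, nonuniqueness, normalized $p$-Laplacian, Perron method,
viscosity solution.

\medskip\noindent
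Mathematics Subject Classification (2020):
Primary: 35A02, Secondary: 35B51, 35D40, 35J70, 35J92.
}

\section{Introduction}

Let $\Om\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain, and let
$f\in C(\overline\Om)$ and $g\in C(\bdy\Om)$.
For an elliptic operator $G[u]=G(\nabla u,D^2u)$, a \emph{solution} of the
Dirichlet problem
\begin{equation}\label{eq-DP}
 G[u]=f \text{ in }\Om,\qquad u=g\text{ on }\bdy\Om,
\end{equation}
is a function $u\in C(\overline\Om)$ which equals $g$ on $\bdy\Om$ and satisfies
the equation in the viscosity sense.
We ask whether $f$ and $g$ determine $u$.

Our model operator is the \emph{normalized $p$-Laplacian}, $1<p<\infty$, given
for $\nabla u\ne0$ by
\[
 \Delta_p^Nu=|\nabla u|^{2-p}\Div(|\nabla u|^{p-2}\nabla u)
 =\Delta u+(p-2)\frac{\langle D^2u\nabla u,\nabla u\rangle}{|\nabla u|^2}.
\]
The equation $\Delta^N_pu=f$ describes tug-of-war with noise and a running payoff,
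see Peres--Sheffield~\cite{PS}.
It is uniformly elliptic, and its solutions are locally $C^{1,\alpha}$ by
Attouchi--Parviainen--Ruosteenoja~\cite{APR}.

Uniqueness is known when $f\equiv0$, by Juutinen--Lindqvist--Manfredi~\cite{JLM},
and when $f$ has a strict sign, see \cite{PS} and
Kawohl--Manfredi--Parviainen~\cite{KMP}.
In the degenerate limiting case $p=\infty$,
Peres--Schramm--Sheffield--Wilson~\cite{PSSW} gave a counterexample in which $f$
changes sign, while Armstrong--Smart~\cite{AS} proved uniqueness for generic $f$.
For finite $p\neq2$ and sign-changing $f$, uniqueness is a well-known open problem,
see e.g.\ the discussion in \cite{APR}, and we are not aware of an earlier solution.
Our main result answers the question in the negative.

\begin{thm}\label{thm-main}
Let $1<p<\infty$, $p\ne2$, and $g\in C(\bdy\Om)$.
Then there is $f\in C_c^\infty(\Om)$ such that the problem
\[
 \Delta_p^Nu=f\text{ in }\Om,\qquad u=g\text{ on }\bdy\Om,
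\]
has uncountably many solutions.
\end{thm}

The scheme of the proof comes from the treatment of the tusk condition by
Bj\"orn--Bj\"orn--Parviainen~\cite{BBP}, which builds on Effros--Kazdan~\cite{EK}.
There a solution is shown to drop by a fixed factor from one scale to the next.
Since the normalized equation is invariant both under dilations and under
multiplication by constants, that estimate can be iterated, and it yields a
H\"older continuous barrier at the tip of the tusk.

We carry out such an iteration at an \emph{interior} point.
The resulting barrier decays so quickly that it is a supersolution across the point.
The value at that point can then be prescribed within an interval,
as if the point belonged to the boundary.
In \cite{BBP} the gain on one scale is supplied by the strong minimum principle.
Here it has a different source: a smooth bump $U$ can satisfy $\int\Delta_p^NU\,dx>0$.
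A fine array of such bumps is thus an almost constant solution, whose right-hand side
has a positive average.
On the other hand, for a function with a much larger gradient the operator is nearly
linear, and such a function responds to that average.
We make this precise using a periodic corrector, as in the perturbed test function
method of Evans~\cite{Evans}.

The argument identifies all operators with the uniqueness property in two classes.
Throughout the paper, $\gamma>-1$. The first class consists of the quasilinear operators
\begin{equation}\label{eq-Q}
 G(q,X)=\tr(a(q)X),
\end{equation}
where $a$ is smooth on $\R^n\setm\{0\}$, symmetric, positive definite and satisfies
$a(sq)=s^\gamma a(q)$ for $s>0$.
We say that $G$ is \emph{in divergence form} if $a$ is the symmetric part of $DA$ for some
$A\in C^\infty(\R^n\setm\{0\};\R^n)$, i.e.\ if $G[u]=\Div A(\nabla u)$ where $\nabla u\ne0$.

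\begin{thm}\label{thm-Q}
Let $G$ be as in \eqref{eq-Q} and fix $g\in C(\bdy\Om)$. Then the following are equivalent\/{\rm:}
\begin{enumerate}
\item[\rm(a)] \eqref{eq-DP} has at most one solution for every $f\in C(\overline\Om)${\rm;}
\item[\rm(b)] \eqref{eq-DP} has at most countably many solutions for every $f\in C_c^\infty(\Om)${\rm;}
\item[\rm(c)] $G$ is in divergence form.
\end{enumerate}
For $G[u]=|\nabla u|^\gamma\Delta_p^Nu$, they hold if and only if $\gamma=p-2$.
\end{thm}

Thus the usual $p$-Laplacian is the only member of the last family for which
the Dirichlet problem always determines its solution.

The second class consists of the singular and degenerate fully nonlinear operators
\begin{equation}\label{eq-F}
 G(q,X)=|q|^\gamma F(X),
\end{equation}
where $F$ is uniformly elliptic and $F(tX)=tF(X)$ for $t\ge0$.
No convexity or smoothness of $F$ is assumed.
Such operators were studied by Birindelli--Demengel~\cite{BD1},~\cite{BD2} and
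Imbert--Silvestre~\cite{IS1}.
The comparison principles in \cite{BD1} and~\cite{BD2} use either a strict inequality
between the right-hand sides or a strictly monotone zero order term.
The next result shows that some such assumption is necessary.

\begin{thm}\label{thm-F}
Let $G$ be as in \eqref{eq-F} and fix $g\in C(\bdy\Om)$.
Then each of\/ {\rm(a)} and\/ {\rm(b)} in Theorem~\ref{thm-Q} holds if and only if $\gamma=0$.
\end{thm}

Nadirashvili's example~\cite{Nad} of nonuniqueness for linear uniformly elliptic
equations depends on rough coefficients and requires $n\ge3$.
The present phenomenon occurs also in the plane, and even among classical solutions.

\begin{thm}\label{thm-classical}
Let $G[u]=|\nabla u|^\gamma\Delta^N_pu$ with $\gamma\ne p-2$, and let $k\ge2$.
Then there are $u,v,f\in C^k(\R^n)$, smooth outside the origin, and a smooth bounded
star-shaped domain $D$ such that
\[
 G[u]=G[v]=f\text{ in }\R^n,\qquad u=v\text{ on }\bdy D\qquad\text{and}\qquad u>v\text{ in }D.
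\]
At each critical point of $u$ or $v$, both $f$ and the Hessian of that function vanish.
\end{thm}

All our right-hand sides change sign.
We do not decide whether uniqueness holds for every continuous $f\ge0$.

\section{Preliminaries}

From now on, $G$ is of the form \eqref{eq-Q} or \eqref{eq-F}.
We write $B_1$ for the open unit ball and $Q=\bigl(-\tfrac12,\tfrac12\bigr)^n$.
There are $0<\lambda\le\Lambda$ such that
\begin{equation}\label{eq-ell}
 |q|^\gamma\M^-(Y)\le G(q,X+Y)-G(q,X)\le|q|^\gamma\M^+(Y)
\end{equation}
for $q\ne0$ and symmetric $X$ and $Y$, where
$\M^+(Y)=\Lambda\tr Y_+-\lambda\tr Y_-$ and $\M^-(Y)=-\M^+(-Y)$ are the Pucci operators.
Fix $m>2$ so large that
\begin{equation}\label{eq-m}
 (m-1)\gamma+m-2>0.
\end{equation}
Then $G[\pm C|x|^m]\to0$ as $x\to0$, for every $C>0$.
The following definition, in the spirit of Ohnuma--Sato~\cite{OS}, covers all
$\gamma>-1$ at once.

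\begin{deff}\label{def-visc}
Let $f$ be continuous. An upper semicontinuous function $u$ is a
\emph{subsolution} of $G[u]=f$ if at every point $x_0$,
\begin{enumerate}
\item[(i)] $G[\phi](x_0)\ge f(x_0)$ whenever $\phi\in C^2$, $\nabla\phi(x_0)\ne0$ and
$u-\phi$ has a local maximum at $x_0$;
\item[(ii)] $f(x_0)\le0$ whenever $u-C|x-x_0|^m$ has a local maximum at $x_0$ for some $C>0$.
\end{enumerate}
A function $v$ is a \emph{supersolution} if $-v$ is a subsolution with right-hand side $-f$
for the operator $\widetilde G(q,X):=-G(-q,-X)$.
A \emph{solution} is both a sub- and a supersolution.
\end{deff}

Note that $\widetilde G$ belongs to the same class as $G$.
If $u$ is a sub- or supersolution with right-hand side $f$, and $b,r>0$, then so is
\begin{equation}\label{eq-scale}
 br\,u(x/r)+\text{constant},\quad\text{with right-hand side }b^{1+\gamma}r^{-1}f(x/r).
\end{equation}

Definition~\ref{def-visc} agrees with the customary ones, because of the following
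well-known translation argument.

\begin{lem}\label{lem-transl}
Let $u$ be upper semicontinuous and satisfy\/ {\rm(i)}.
Assume that $x_0$ is an isolated critical point of $\phi\in C^2$ and a strict local
maximum point of $u-\phi$.
Then either $u$ is constant near $x_0$, or $\limsup_{x\to x_0}G[\phi](x)\ge f(x_0)$.
\end{lem}

\begin{proof}
Let $x_h$ maximize $u-\phi(\,\cdot-h)$ over a small fixed closed ball around $x_0$.
Then $x_h\to x_0$ as $h\to0$.
If $x_h\ne x_0+h$ along a sequence $h\to0$, then (i) gives the second alternative.
Otherwise $u(x)-u(x_0+h)\le C|x-x_0-h|^2$ for all small $h$ and all $x$ near $x_0$,
and so $u$ is constant near $x_0$.
\end{proof}

Taking $\phi=2C|x-x_0|^m$, we see that (ii) can be replaced by the requirement that
$f\le0$ in every open set where $u$ is constant, as in \cite{BD2}.
Taking nondegenerate quadratic polynomials, we see that for $\gamma\ge0$ our definition is
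equivalent to the one using the semicontinuous envelopes of $G$, as in
Crandall--Ishii--Lions~\cite{CIL}.
In particular, it is the usual definition for $\Delta_p^N$.

As usual, subsolutions are preserved under locally uniform limits and under
upper semicontinuous envelopes of bounded suprema.
For (ii), this follows by doubling $C$ to make the maximum strict, and then
using \eqref{eq-m} at those approximating maximum points which differ from $x_0$.

\section{Perron solutions and interior barriers}

Since the comparison principle will fail, we apply the Perron method to a perturbed equation.

\begin{lem}\label{lem-Perron}
Let $f\in C(\overline\Om)$, and let $w_-,w_+\in C(\overline\Om)$ be a sub- and a
supersolution of $G[w]=f$ in $\Om$, respectively.
Assume that $w_-\le w_+$, with equality on $\bdy\Om$.
Then there is a solution $w\in C(\overline\Om)$ with $w_-\le w\le w_+$.
\end{lem}

\begin{proof}
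For $0<\eps<1$ consider the equation
\begin{equation}\label{eq-proper}
 G[w]=f_\eps(x,w):=f(x)+\eps(w-w_-(x)),
\end{equation}
for which $w_-$ and $w_+$ are still a sub- and a supersolution.
It has a comparison principle.
Indeed, let $w_1$ and $w_2$ be a bounded sub- and supersolution, semicontinuous on
$\overline\Om$, with $w_1\le w_2$ on $\bdy\Om$ and $\max(w_1-w_2)>0$.
For large $j$, the function $w_1(x)-w_2(y)-j|x-y|^m$ has a maximum point
$(x_j,y_j)\in\Om\times\Om$, and $x_j-y_j\to0$. We have
\[
 f_\eps(x_j,w_1(x_j))\le f_\eps(y_j,w_2(y_j)).
\]
This follows from (ii) if $x_j=y_j$. Otherwise it follows from (i) and the theorem on sums
\cite[Theorem~3.2]{CIL}, since the two test gradients are equal and nonzero.
Letting $j\to\infty$ gives $\eps\max(w_1-w_2)\le0$, a contradiction.

Let $w_\eps$ be the supremum of all subsolutions of \eqref{eq-proper} between $w_-$ and $w_+$.
As in \cite[Section~4]{CIL}, its upper envelope is a subsolution and its lower envelope
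$w_*$ is a supersolution.
(If $w_*$ violates the counterpart of (ii) at $x_0$, then $f_\eps(x_0,w_*(x_0))<0$.
The usual bump construction then works with $w_*(x_0)+\delta-2C|x-x_0|^m$,
which is a subsolution near $x_0$ for small $\delta$, by \eqref{eq-m}.)
By comparison, $w_\eps$ is a continuous solution of \eqref{eq-proper}.

The functions $w_\eps$ are uniformly bounded. Since $\gamma>-1$, they satisfy
\[
 \M^+(D^2w_\eps)\ge-C|\nabla w_\eps|\quad\text{and}\quad\M^-(D^2w_\eps)\le C|\nabla w_\eps|
 \qquad\text{where }|\nabla w_\eps|\ge1,
\]
in the viscosity sense and with $C$ independent of $\eps$.
By Imbert--Silvestre~\cite[Theorem~1.1]{IS2}, a bounded family of continuous functions
satisfying these inequalities is locally uniformly H\"older continuous.
A subsequence therefore converges locally uniformly, as $\eps\to0$, to a solution $w$.
It is continuous up to the boundary since $w_-\le w\le w_+$.
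\end{proof}

\begin{deff}\label{def-barrier}
The operator $G$ \emph{has an interior barrier} if there are $f\in C_c^\infty(B_1)$,
$u,v\in C(\R^n)$ and $K>0$ such that
\begin{enumerate}
\item[(i)] $u$ is a subsolution and $v$ is a supersolution of $G[w]=f$ in $\R^n$;
\item[(ii)] $u\le v$ in $\R^n$ and $u(0)=v(0)=0$;
\item[(iii)] $u=0$ and $v=K$ in $\R^n\setm B_1$.
\end{enumerate}
\end{deff}

\begin{prop}\label{prop-nonuniq}
Assume that $G$ or $\widetilde G$ has an interior barrier. Let $x_0\in\Om$ and $g\in C(\bdy\Om)$.
Then there are $f\in C_c^\infty(\Om)$ and a nondegenerate interval $I$ such that, for every
$t\in I$, the problem \eqref{eq-DP} has a solution with the value $t$ at $x_0$.
\end{prop}

\begin{proof}
By changing signs we may assume that $G$ has an interior barrier.
By \eqref{eq-scale} and a translation, we can replace $B_1$ by a ball $B\Subset\Om$ centred
at $x_0$, and arrange that $K>\max g-\min g$.
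Let $t\in I:=[\max g-K,\min g]$, so that $t\le g\le t+K$.

The Dirichlet problem for the Pucci equations is solvable in bounded Lipschitz domains,
see \cite{CKLS}. Let $h_\pm$ solve $\M^\pm(D^2h_\pm)=0$ in $\Om\setm\overline B$, with
$h_\pm=g$ on $\bdy\Om$, and with $h_-=t$ and $h_+=t+K$ on $\bdy B$.
Then $t\le h_-\le h_+\le t+K$ by comparison. Set
\[
 w_-=\begin{cases}u+t&\text{in }B,\\ h_-&\text{in }\overline\Om\setm B,\end{cases}
 \qquad\text{and}\qquad
 w_+=\begin{cases}v+t&\text{in }B,\\ h_+&\text{in }\overline\Om\setm B.\end{cases}
\]
By \eqref{eq-ell}, $w_-$ is a subsolution in $\Om\setm\overline B$, where $f=0$.
Moreover $w_-\ge u+t$ with equality in $\overline B$, so a function touching $w_-$ from above
at a point of $\overline B$ also touches $u+t$.
Hence $w_-$ is a subsolution in $\Om$, and similarly $w_+$ is a supersolution.
Since $w_-(x_0)=w_+(x_0)=t$, Lemma~\ref{lem-Perron} gives the required solution.
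\end{proof}

\section{Construction of the barrier}

For a function $f_0$ supported in $Q$, let $\hat f_0$ denote its $\Z^n$-periodic extension.

\begin{deff}\label{def-cell}
A \emph{cell} for $G$ consists of $U\in C_c(Q)$, $f_0\in C_c^\infty(Q)$, $\delta>0$ and a
function $\chi(q,y)$, which is $\Z^n$-periodic in $y$, such that $U$ is a subsolution of
$G[U]=f_0$ in $\R^n$ and
\begin{equation}\label{eq-cell}
 G(q,D_y^2\chi(q,y))\le\hat f_0(y)-\delta\quad\text{for }q\ne0\text{ and }y\in\R^n.
\end{equation}
In the case \eqref{eq-Q}, $\chi$ is required to be smooth.
In the case \eqref{eq-F}, we require that $\chi(q,y)=|q|^{-\gamma}\chi_0(y)$ with $\chi_0$
Lipschitz, and \eqref{eq-cell} means that $F(D^2\chi_0)\le\hat f_0-\delta$ in the viscosity sense.
\end{deff}

The point is that the gradient is frozen in \eqref{eq-cell}, but not in the inequality for $U$.
Cells will be found in Sections~\ref{sect-Q} and~\ref{sect-F}.
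We first use them to obtain the gain on one scale: a supersolution can double its slope
across a shell, while a subsolution with the same right-hand side vanishes on both sides of it.

Fix a smooth function $H:[0,1]\to(0,\infty)$ such that
\[
 H(0)=1,\quad H(1)=2\quad\text{and}\quad
 \lambda H'+(n-1)\Lambda H<0\text{ on }\bigl[0,\tfrac13\bigr]\cup\bigl[\tfrac23,1\bigr].
\]
For $R\ge1$, let
\[
 S_R=\{x:R\le|x|\le R+1\}\quad\text{and}\quad V(x)=\int_0^{|x|-R}H(s)\,ds,\quad x\in S_R.
\]

\begin{lem}\label{lem-shell}
Assume that $G$ has a cell. Then for every $R\ge1$ there are $f_R\in C^\infty(S_R)$ and
$u_R,v_R\in C(S_R)$ such that
\begin{enumerate}
\item[\rm(a)] $u_R$ is a subsolution and $v_R$ is a supersolution of $G[w]=f_R$ in the interior
of $S_R$, and $u_R\le v_R${\rm;}
\item[\rm(b)] $u_R=f_R=0$ and $v_R=V$ near $\bdy S_R${\rm;}
\item[\rm(c)] $u_R$, $v_R$, $f_R$ and each derivative of $f_R$ are bounded independently of $R$.
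\end{enumerate}
\end{lem}

\begin{proof}
Let $0<\tau,\ell<1$ be small parameters.
All constants in this proof, including those in the $O$-terms, are independent of $R$,
$\tau$ and $\ell$.
Let $\zeta(x)=\zeta_0(|x|-R)$, where $\zeta_0\in C_c^\infty\bigl(\bigl(\tfrac14,\tfrac34\bigr)\bigr)$,
$0\le\zeta_0\le1$ and $\zeta_0=1$ on $\bigl[\tfrac13,\tfrac23\bigr]$.
We have $|\nabla V|=H$, and the eigenvalues of $D^2V$ are $H'$ and, $n-1$ times, $H/|x|$.
The choice of $H$ thus gives $c_0>0$ such that
\begin{equation}\label{eq-V}
 |\nabla V|^\gamma\M^+(D^2V)\le-c_0+C\zeta\quad\text{in }S_R.
\end{equation}

Define
\begin{align*}
 u_R(x)&=\sum_{k\in\Z^n}(\tau\zeta(\ell k))^{1/(1+\gamma)}\,\ell\,U(x/\ell-k),\\
 f_R(x)&=\sum_{k\in\Z^n}\frac{\tau\zeta(\ell k)}{\ell}f_0(x/\ell-k),\\
 v_R(x)&=V(x)+\tau\ell\,\zeta(x)\,\chi(\nabla V(x),x/\ell).
\end{align*}
The terms in the sums have compact supports in the disjoint cubes $\ell(k+Q)$.
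So $u_R$ is a subsolution of $G[w]=f_R$, by \eqref{eq-scale}.
For small $\ell$, the functions $u_R$, $f_R$ and $v_R-V$ vanish unless
$\tfrac18<|x|-R<\tfrac78$.
There $V\ge\tfrac18\min H$, while $|u_R|+|v_R-V|\le C\ell$.
Hence (b) holds and $u_R\le v_R$, if $\ell$ is small.
Since $\zeta$ is Lipschitz,
\begin{equation}\label{eq-fR}
 f_R(x)=\frac{\tau\zeta(x)}{\ell}\hat f_0(x/\ell)+O(\tau).
\end{equation}

To show that $v_R$ is a supersolution, consider first the case \eqref{eq-Q}. Then
\begin{equation}\label{eq-derivs}
 \nabla v_R=\nabla V+O(\tau)\quad\text{and}\quad
 D^2v_R=\frac{\tau\zeta}{\ell}D_y^2\chi+D^2V+O(\tau).
\end{equation}
In particular $|\nabla v_R|\ge\tfrac12\min H$ for small $\tau$.
By \eqref{eq-ell}, \eqref{eq-cell} and \eqref{eq-V},
\begin{equation}\label{eq-frozen}
 G(\nabla V,D^2v_R)\le\frac{\tau\zeta}{\ell}\bigl(\hat f_0(x/\ell)-\delta\bigr)-c_0+C\zeta+C\tau.
\end{equation}
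Replacing $\nabla V$ by $\nabla v_R$ on the left-hand side costs at most
$C\tau(1+\tau\zeta/\ell)$. Together with \eqref{eq-fR}, this gives
\begin{equation}\label{eq-final}
 G[v_R]-f_R\le-(\delta-C_1\tau)\frac{\tau\zeta}{\ell}+C_1\zeta-c_0+C_1\tau
\end{equation}
for some constant $C_1$.
We first fix $\tau$ so small that also $C_1\tau\le\tfrac12\min\{\delta,c_0\}$, and then $\ell$ so
small that also $\delta\tau/(2\ell)\ge C_1$.
The right-hand side in \eqref{eq-final} is then negative.

In the case \eqref{eq-F}, let $\phi\in C^2$ touch $v_R$ from below at $x_1$.
If $\zeta(x_1)>0$, define $\psi$ near $x_1/\ell$ by
\[
 \phi(x)=V(x)+\tau\ell\,\zeta(x)|\nabla V(x)|^{-\gamma}\psi(x/\ell).
\]
Then $\psi\in C^2$ touches $\chi_0$ from below at $x_1/\ell$, so at that point
$|\psi|+|\nabla\psi|\le C$ and $F(D^2\psi)\le\hat f_0-\delta$.
Thus \eqref{eq-derivs} and \eqref{eq-frozen} hold at $x_1$, with $\phi$ and $\psi$ in place of
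$v_R$ and $\chi_0$.
If $\zeta(x_1)=0$, then $|v_R-V|\le C\tau|x-x_1|^2$.
So $\nabla\phi=\nabla V$ and $D^2\phi\le D^2V+C\tau I$ at $x_1$, and again
\eqref{eq-frozen} holds for $\phi$.
Replacing $\nabla V$ by $\nabla\phi$ now multiplies \eqref{eq-frozen} by a positive factor
$1+O(\tau)$, which changes its right-hand side by at most $C\tau(1+\tau\zeta/\ell)$.
Hence every such $\phi$ has nonzero gradient and satisfies \eqref{eq-final} at $x_1$,
and we choose $\tau$ and $\ell$ as before.

Finally, (c) holds because $\tau$ and $\ell$ do not depend on $R$.
\end{proof}

We now iterate. The shells are taken thinner than dyadic ones, so that the geometric gain
beats every power of the radius. This is what makes $f$ smooth.

\begin{prop}\label{prop-barrier}
If $G$ has a cell, then it has an interior barrier.
\end{prop}

\begin{proof}
For $j=1,2,\ldots$, the dilation by $N_j=j(j+1)$ maps
$\Sigma_j=\{x:1/(j+1)\le|x|\le1/j\}$ onto $S_j$. For $x\in\Sigma_j$, let
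\begin{gather*}
 u(x)=\frac{2^{-j}}{N_j}u_j(N_jx),\qquad v(x)=K_j+\frac{2^{-j}}{N_j}v_j(N_jx),\\
 f(x)=2^{-j(1+\gamma)}N_jf_j(N_jx),
\end{gather*}
where
\[
 K_j=\sum_{i>j}\frac{2^{-i}}{N_i}\int_0^1H(s)\,ds,\quad j=0,1,\ldots.
\]
Let $u(0)=v(0)=f(0)=0$, and let $u=f=0$ and $v=K:=K_0$ outside $B_1$.

The derivatives of $f$ of order $k$ are at most $C_k2^{-j(1+\gamma)}N_j^{k+1}$ in $\Sigma_j$.
As $\gamma>-1$, it follows that $f\in C_c^\infty(B_1)$.
The functions $u$ and $v$ are continuous, $u\le v$, and $|u|+|v|\le C2^{-j}$ in $\Sigma_j$.
In particular, they are differentiable at $0$ with zero gradient.
Since $f(0)=0$, all conditions in Definition~\ref{def-visc} hold at the origin.

By \eqref{eq-scale} and Lemma~\ref{lem-shell}, $u$ is a subsolution at all other points, and
$v$ is a supersolution off the spheres $|x|=1/j$.
Near such a sphere, $f=0$ and $v$ is radial.
If $j\ge2$, the two one-sided radial derivatives $2^{-j}H(1)$ and $2^{1-j}H(0)$ agree.
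The Hessian of a test function from below is then dominated by the one-sided Hessians of $v$,
for which $G$ is negative by \eqref{eq-V}.
At $|x|=1$ the radial derivative jumps from $1$ to $0$, so no $C^2$ function touches $v$ from below.
Thus $v$ is a supersolution in $\R^n$.
\end{proof}

\section{Quasilinear operators}\label{sect-Q}

\emph{In this section, $G$ is as in \eqref{eq-Q}.}

\medskip

Let $b(r)=\exp(-1/(r(1-r)))$ for $0<r<1$, and $b(r)=0$ otherwise. Set
\[
 U_0(x)=\int_{|x|}^\infty b(r)\,dr.
\]
By a \emph{bump} we mean a function $U=U_0+\psi$, where $\psi\in C_c^\infty(B_1\setm\{0\})$
and $\nabla U\ne0$ in $B_1\setm\{0\}$.
In $B_1\setm\{0\}$, the function $G[U_0]$ is the product of $b(r)^{1+\gamma}$, $r=|x|$, and a smooth
function whose derivatives grow at most polynomially in $1/(r(1-r))$.
Hence for every bump, $G[U]$ extends by zero to a function in $C_c^\infty(\R^n)$,
and $U$ is a smooth solution in $\R^n$ with this right-hand side.

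\begin{lem}\label{lem-Qcell}
If $\int G[U]\,dx\ne0$ for some bump $U$, then $G$ or $\widetilde G$ has a cell.
\end{lem}

\begin{proof}
Replacing $(G,U)$ by $(\widetilde G,-U)$ if necessary, and rescaling by \eqref{eq-scale},
we may assume that $U$ and $f_0=G[U]$ have compact support in $Q$ and that $\delta:=\int f_0\,dx>0$.
Write $\hat f_0(y)=\delta+\sum_{k\ne0}c_ke^{2\pi i\langle k,y\rangle}$, where the coefficients
decay rapidly. Then
\[
 \chi(q,y)=-\sum_{k\ne0}\frac{c_ke^{2\pi i\langle k,y\rangle}}{4\pi^2\langle a(q)k,k\rangle}
\]
is real and smooth, and satisfies \eqref{eq-cell} with equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
For $G[u]=|\nabla u|^\gamma\Delta_p^Nu$ we have $G[U_0]=-b^\gamma((p-1)b'+(n-1)b/r)$.
An integration by parts gives
\begin{equation}\label{eq-integral}
 \int_{\R^n}G[U_0]\,dx
 =(n-1)|\bdy B_1|\,\frac{p-2-\gamma}{1+\gamma}\int_0^1b(r)^{1+\gamma}r^{n-2}\,dr.
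\end{equation}
This is nonzero if $\gamma\ne p-2$, and in particular if $\gamma=0$ and $p\ne2$.
Now apply Lemma~\ref{lem-Qcell} and Propositions~\ref{prop-barrier} and~\ref{prop-nonuniq}.
\end{proof}

For Theorem~\ref{thm-Q} we need two more lemmas.
Indices after a comma denote derivatives with respect to $q$, and we sum over repeated indices.
Suppose that a smooth matrix function $a$, homogeneous of degree $\gamma$ but not necessarily
positive, is the symmetric part of $DA$ in $\R^n\setm\{0\}$. Then
\[
 A_{i,jk}=a_{ij,k}+a_{ik,j}-a_{jk,i},\quad\text{and so}\quad|D^2A(q)|\le C|q|^{\gamma-1}.
\]
Integrating along rays and spheres shows that $A$ extends continuously to $0$ and belongs to
$W^{1,1}_{\rm loc}(\R^n)$.
If $\gamma<0$, then $DA$ has a skew-symmetric limit at infinity.
After subtracting an affine map, which does not change $a$, we may therefore assume that
\begin{equation}\label{eq-growth}
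 |A(q)|\le C|q|^{1+\gamma}\quad\text{when }\gamma<0.
\end{equation}

\begin{lem}\label{lem-div}
If $\int G[U]\,dx=0$ for every bump $U$, then $G$ is in divergence form.
\end{lem}

\begin{proof}
The first variation of the integral vanishes at every bump. Thus, in $B_1\setm\{0\}$,
\begin{align*}
 0&=\bdy_i\bdy_j\bigl(a_{ij}(\nabla U)\bigr)-\bdy_k\bigl(a_{ij,k}(\nabla U)U_{ij}\bigr)\\
 &=a_{ij,kl}(\nabla U)(U_{ik}U_{jl}-U_{ij}U_{kl}),
\end{align*}
where $U_{ij}=\bdy_i\bdy_jU$. The gradient of $U_0$ takes every direction.
By adding a quadratic polynomial times a cutoff function with small support, we can give the
Hessian at a chosen point any value without changing the gradient there.
By homogeneity, $a_{ij,kl}(q)(X_{ik}X_{jl}-X_{ij}X_{kl})=0$ for all $q\ne0$ and all symmetric $X$.

With $X=\xi\otimes\xi+\eta\otimes\eta$, this says that $R_{ijkl}\xi_i\eta_j\xi_k\eta_l=0$, where
\[
 R_{ijkl}=a_{ik,jl}+a_{jl,ik}-a_{il,jk}-a_{jk,il}.
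\]
The tensor $R$ has the symmetries of a curvature tensor and its sectional curvatures vanish,
so $R=0$. These are the classical Saint-Venant conditions.
They state that the forms $(a_{ik,j}-a_{jk,i})\,dq_k$ are closed.
On the universal cover of $\R^n\setm\{0\}$, these forms thus have primitives
$\omega_{ij}=-\omega_{ji}$.
The forms $(a_{ij}+\omega_{ij})\,dq_j$ are then also closed, and their primitives $A_i$ give
a field such that $a$ is the symmetric part of $DA$.
If $n\ge3$, then $\R^n\setm\{0\}$ is simply connected and we are done.

Let $n=2$ and $q^\perp=(-q_2,q_1)$.
The field $A$ is unique up to adding fields $c+\kappa q^\perp$, with $c\in\R^2$ and $\kappa\in\R$.
After one turn around the origin, $A$ therefore changes by such a field $P(q)=c+\kappa q^\perp$,
which does not depend on the choice of $A$.
Since $s^{-1-\gamma}A(sq)$ is another choice, $P$ is homogeneous of degree $1+\gamma>0$.
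Hence $c=0$, and $\kappa=0$ unless $\gamma=0$.

If $\gamma=0$, then $\bar A=A-(\kappa/2\pi)(\arg q)q^\perp$ is single-valued, and the symmetric part
of $D\bar A$ is $a-(\kappa/2\pi)q^\perp\otimes q^\perp/|q|^2$. So $\bar A$ is continuous at $0$, and
\[
 G[U_0]=\Div\bar A(\nabla U_0)-\frac{\kappa}{2\pi}\frac{b(r)}{r}\quad\text{in }B_1\setm\{0\}.
\]
Integration gives $0=-\kappa\int_0^1b\,dr$. Thus $\kappa=0$ also in this case, and $A$ is single-valued.
\end{proof}

The proof of the next lemma follows the method used by Julin--Juutinen~\cite{JJ} for the $p$-Laplacian.

\begin{lem}\label{lem-uniq}
If $G$ is in divergence form and $f\in C(\overline\Om)$, then \eqref{eq-DP} has at most one solution.
\end{lem}

\begin{proof}
Let $u$ and $v$ be solutions and let $c>0$.
Choose an open set $\Om'\Subset\Om$ containing $\bigl\{u-v\ge\tfrac12c\bigr\}$. The functions
\[
 u_j(x)=\max_{y\in\overline\Om}(u(y)-j|x-y|^m)\quad\text{and}\quad
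 v_j(x)=\min_{y\in\overline\Om}(v(y)+j|x-y|^m)
\]
converge uniformly to $u$ and $v$, and $u_j$ is Lipschitz and semiconvex in $\Om'$.
Let $j$ be large, let $u_j$ be twice differentiable at $x\in\Om'$, and let $y\in\Om$ be a
corresponding maximum point.
Then $q=\nabla u_j(x)$ and $X=D^2u_j(x)$ form a superjet of $u$ at $y$, and
\begin{equation}\label{eq-semiconvex}
 |q|=jm|x-y|^{m-1},\qquad X\ge-C_j|q|^{(m-2)/(m-1)}I.
\end{equation}
If $q\ne0$, then $G(q,X)\ge f(y)\ge f(x)-\eps_j$, where $0<\eps_j\to0$ is independent of $x$.
If $q=0$, then $y=x$ and $X\ge0$, and $f(x)\le0$ by Definition~\ref{def-visc}\,(ii).

Let $A^\sigma$ and $a^\sigma\ge0$ be standard mollifications of $A$ and $a$.
Mollifying $u_j$ and using its semiconvexity and Fatou's lemma, we get
\[
 \Div A^\sigma(\nabla u_j)\ge\tr(a^\sigma(\nabla u_j)D^2u_j)
\]
in the sense of distributions, with the pointwise Hessian on the right-hand side.
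If $\gamma\ge0$, then $a^\sigma$ is locally bounded uniformly for small $\sigma$, while
$|a^\sigma(q)|\le C|q|^\gamma$ if $\gamma<0$.
By \eqref{eq-m} and \eqref{eq-semiconvex}, the right-hand side is thus bounded from below
uniformly in $\sigma$.
Using Fatou's lemma as $\sigma\to0$, and treating $v_j$ in the same way, we obtain
\begin{equation}\label{eq-weak}
 \Div A(\nabla u_j)\ge f-\eps_j\quad\text{and}\quad\Div A(\nabla v_j)\le f+\eps_j\quad\text{in }\Om'.
\end{equation}

Integrating $a$ along segments shows that
\[
 \langle A(q)-A(q'),q-q'\rangle\ge C^{-1}(|q|+|q'|)^\gamma|q-q'|^2.
\]
Testing \eqref{eq-weak} with $z_j=(u_j-v_j-c)_+$, which for large $j$ is supported in
$\bigl\{u-v\ge\tfrac12c\bigr\}$, therefore yields
\[
 \int_{\{\nabla z_j\ne0\}}(|\nabla u_j|+|\nabla v_j|)^\gamma|\nabla z_j|^2\,dx\le C\eps_j.
\]
For $\gamma\ge0$, this gives $\nabla z_j\to0$ in $L^{2+\gamma}$.
For $\gamma<0$, the same follows from H\"older's inequality, since $\nabla u_j$ and $\nabla v_j$
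are bounded in $L^{2+\gamma}_{\rm loc}(\Om')$ by \eqref{eq-growth}, \eqref{eq-weak} and the usual
Caccioppoli estimate.
By the Poincar\'e inequality, $(u-v-c)_+=0$.
Letting $c\to0$ and interchanging $u$ and $v$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Q}]
Clearly (a) implies (b), and (c) implies (a) by Lemma~\ref{lem-uniq}.
If (c) fails, then $G$ or $\widetilde G$ has a cell, by Lemmas~\ref{lem-div} and~\ref{lem-Qcell}.
Then (b) fails by Propositions~\ref{prop-barrier} and~\ref{prop-nonuniq}.
The last statement follows from \eqref{eq-integral} when $\gamma\ne p-2$, and by taking
$A(q)=|q|^{p-2}q$ when $\gamma=p-2$.
\end{proof}

\section{Fully nonlinear operators}\label{sect-F}

\emph{In this section, $G$ is as in \eqref{eq-F}.}

\medskip

Integration is no longer useful here. Instead we truncate a fundamental solution at two
distant levels, where the weights $|\nabla u|^\gamma$ are of very different sizes.
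We need the following result of Armstrong--Sirakov--Smart~\cite{ASS}.
If $F$ is uniformly elliptic and positively homogeneous, then there are $\alpha>-1$ and a viscosity
solution $\Phi$ of $F(D^2\Phi)=0$ in $\R^n\setm\{0\}$ such that, for all $t>0$,
\[
 \begin{cases}
 \Phi(tx)=t^{-\alpha}\Phi(x)\text{ and }\alpha\Phi>0,&\text{if }\alpha\ne0,\\
 \Phi(tx)=\Phi(x)-\log t,&\text{if }\alpha=0.
 \end{cases}
\]
By the interior $C^{1,\alpha}$ theory \cite[Chapter~5]{CC}, $\Phi\in C^1(\R^n\setm\{0\})$.

\begin{lem}\label{lem-Fcell}
If $\gamma\ne0$, then $G$ has a cell.
\end{lem}

\begin{proof}
Let $s=1$ if $\gamma<0$, and $s=-1$ if $\gamma>0$.
Take $\Phi$ and $\alpha$ as above for the operator $X\mapsto sF(sX)$, so that $F(D^2(s\Phi))=0$.
Let $\rho=(\alpha\Phi)^{-1/\alpha}$ if $\alpha\ne0$, and $\rho=e^{-\Phi}$ if $\alpha=0$.
Away from the origin, $\rho$ is positive, $C^1$ and homogeneous of degree one, so
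$|\nabla\rho|$ lies between two positive constants.

For $0\le\theta\in C_c^\infty((0,\infty))$, let
\[
 P_\theta(x)=s\int_{\rho(x)}^\infty\theta(r)r^{-\alpha-1}\,dr
 \quad\text{and}\quad E=-s\theta'(\rho)\rho^{-\alpha-1}.
\]
Then $P_\theta\in C^1_c(\R^n)$, $|\nabla P_\theta|=\theta(\rho)\rho^{-\alpha-1}|\nabla\rho|$ and, formally,
\[
 D^2P_\theta=\theta(\rho)D^2(s\Phi)+E\,\nabla\rho\otimes\nabla\rho.
\]
Consequently, in the viscosity sense,
\begin{equation}\label{eq-P}
 C^{-1}E_+-CE_-\le F(D^2P_\theta)\le CE_+-C^{-1}E_-.
\end{equation}
Indeed, where $\theta(\rho)>0$, $P_\theta$ is a smooth function of $s\Phi$ with positive derivative,
and the calculation can be made on test functions.
At the remaining points, $E=0$ and $P_\theta$ is twice differentiable with zero Hessian.

Let $\sigma>0$ be small. Set $(r_+,r_-)=(1,\sigma)$ if $\gamma<0$, and $(r_+,r_-)=(\sigma,1)$ if $\gamma>0$.
Also let
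\[
 \mu_\pm=r_\pm^{-(\alpha+1)\gamma},\quad e_\pm=r_\pm^{-\alpha-2}\quad\text{and}\quad
 A_\pm(t_1,t_2)=\{x:t_1r_\pm\le\rho(x)\le t_2r_\pm\}.
\]
Since $\alpha>-1$, in both cases $\mu_+/\mu_-\to\infty$ as $\sigma\to0$.

We use two functions $\theta_1$ and $\theta_2$.
Each rises from $0$ to $1$ on an interval at scale $\sigma$, equals $1$ up to an interval at
scale $1$, and falls to $0$ on that interval.
The transitions are dilates of fixed profiles, with nonzero derivative in the open intervals.
Thus $E>0$ in the transition at scale $r_+$, and $E<0$ in the one at scale $r_-$.
The intervals are
\begin{align*}
 &(2r_+,3r_+)\text{ and }(2r_-,3r_-)&&\text{for }\theta_1,\\
 &(2.2r_+,2.8r_+)\text{ and }(r_-,4r_-)&&\text{for }\theta_2.
\end{align*}
Replacing $\theta_1$ by a large integer power of itself, we can assume that
$\theta_1^\gamma|\theta_1'|\le C/r_\pm$ in the transitions.
The constants below are positive and independent of $\sigma$.

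Let $U=P_{\theta_1}$. By \eqref{eq-P}, at the points where $\nabla U\ne0$ we have, in the viscosity sense,
\[
 G[U]\ge\begin{cases}
 c_1\mu_+e_+&\text{in }A_+(2.1,2.9),\\
 -C_1\mu_-e_-&\text{in }A_-(2,3),\\
 0&\text{elsewhere}.\end{cases}
\]
Choose smooth $0\le\xi_\pm\le1$ such that $\xi_+=1$ on $A_+(2.2,2.8)$ and $\xi_-=1$ on $A_-(2,3)$,
with supports in $A_+(2.1,2.9)$ and $A_-(1.5,3.5)$, respectively. Let
\[
 f_0=c_1\mu_+e_+\xi_+-C_1\mu_-e_-\xi_-.
\]
Since $f_0\le0$ where $\nabla U=0$, the function $U$ is a subsolution of $G[U]=f_0$.

Next, let $\mu=(\mu_+\mu_-)^{1/2}$ and $\chi_1=\mu P_{\theta_2}$. By \eqref{eq-P},
\[
 F(D^2\chi_1)\le\begin{cases}
 C_2\mu e_+&\text{in }A_+(2.2,2.8),\\
 -c_2\mu e_-&\text{in }A_-(1.5,3.5),\\
 0&\text{elsewhere}.\end{cases}
\]
Fix $\sigma$ so small that $C_2\mu\le\tfrac12c_1\mu_+$ and $c_2\mu\ge C_1\mu_-$.
Then $F(D^2\chi_1)\le f_0$ in $\R^n$, and $F(D^2\chi_1)\le f_0-\delta_0$ in some ball
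$B(y_0,r_0)$, for some $\delta_0>0$.
After replacing $U$, $\chi_1$ and $f_0$ by $rU(y/r)$, $r\chi_1(y/r)$ and $f_0(y/r)/r$ with $r$ small,
we may assume that this ball and all the supports lie in $Q$.

It remains to make the inequality strict everywhere.
Let $\omega(y)=-e^{-L|y|^2}$, with $L$ so large that $\M^+(D^2\omega)<0$ for $r_0\le|y|\le\sqrt n$, and set
\[
 \chi_0(y)=\hat\chi_1(y)+\eps\min_{k\in\Z^n}\omega(y-y_0-k).
\]
This function is periodic and Lipschitz, and the minimum is attained at the lattice points $k$
closest to $y-y_0$.
A function touching $\chi_0$ from below at $y$ also touches
$\hat\chi_1+\eps\omega(\,\cdot-y_0-k)$, for such $k$.
By \eqref{eq-ell}, for small $\eps>0$ there is thus $\delta>0$ such that
$F(D^2\chi_0)\le\hat f_0-\delta$ in $\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-F}]
If $\gamma\ne0$, then (b), and hence (a), fails by Lemma~\ref{lem-Fcell} and
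Propositions~\ref{prop-barrier} and~\ref{prop-nonuniq}.
For $\gamma=0$, uniqueness is classical: if $u$ is a solution, then $u+\eps|x|^2$ is a subsolution with
right-hand side $f+2n\lambda\eps$, and it can be compared with any other solution by doubling the
variables, see \cite[Section~5.C]{CIL}.
\end{proof}

\section{Classical solutions}

In this section we make the construction exactly self-similar.
This gives only finite smoothness at the origin, but it allows us to turn the barrier into a solution.

\begin{proof}[Proof of Theorem~\ref{thm-classical}]
Write $G$ in the form \eqref{eq-Q}. For $\beta>1$, let
\[
 \beta'=(\beta-1)(1+\gamma)-1\quad\text{and}\quad\kappa=(p-1)(\beta-1)+n-1.
\]
Choose $\beta$ so that $\beta>k$, $\beta'>k$ and $(1+\gamma)\beta\kappa$ is not an integer.
The function $v_0=|x|^\beta$ satisfies $G[v_0]=\beta^{1+\gamma}\kappa|x|^{\beta'}>0$ for $x\neq0$.
Fix $s>n$ and consider the Banach spaces
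\begin{align*}
 \mathcal X&=\{z\in W^{2,s}_{\rm loc}(\R^n\setm\{0\}):z(2x)=2^\beta z(x)\},\\
 \mathcal C&=\{z\in C^1(\R^n\setm\{0\}):z(2x)=2^\beta z(x)\},\\
 \mathcal Y&=\{h\in L^s_{\rm loc}(\R^n\setm\{0\}):h(2x)=2^{\beta'}h(x)\},
\end{align*}
with the norms taken over $S_1=\{x:1\le|x|\le2\}$.
The embedding $\mathcal X\subset\mathcal C$ is compact.
The map $w\mapsto G[w]\in\mathcal Y$ is $C^2$ on the set of those $w\in\mathcal X$ which are close
to $v_0$ in $\mathcal C$, and its first two derivatives are bounded on bounded subsets of this set.

In polar coordinates, the derivative at $v_0$ is
\[
 Lz=|\nabla v_0|^\gamma\Bigl((p-1)z_{rr}+\frac{n-1+\gamma\kappa}{r}z_r+\frac1{r^2}\Delta_{\bdy B_1}z\Bigr).
\]
After factoring out powers of $r$, this is a scalar elliptic operator on the compact manifold
$(\R/(\log2)\Z)\times\bdy B_1$, so $L:\mathcal X\to\mathcal Y$ has index zero.
On the mode $r^{\nu}Y_j$, where $\nu=\beta+it$, $t\in\R$, and $Y_j$ is a spherical harmonic of degree $j$,
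its multiplier is a nonzero constant times
\[
 (p-1)\nu(\nu-1)+(n-1+\gamma\kappa)\nu-j(j+n-2).
\]
The imaginary part of this number is $t((p-1)\beta+(1+\gamma)\kappa)$, and its value for $t=0$ is
$(1+\gamma)\beta\kappa-j(j+n-2)\ne0$.
Hence $L$ is injective, and thus an isomorphism.

By \eqref{eq-integral}, \eqref{eq-scale} and the oddness of $G$, there is a rescaled bump or
negative bump $U\in C_c^\infty(Q)$ such that $f_0=G[U]\in C_c^\infty(Q)$ and $\int f_0\,dx=1$.
For $x\in S_1$, let
\begin{align*}
 u_\ell(x)&=\sum_i\bigl(\ell\,G[v_0](\ell i)\bigr)^{1/(1+\gamma)}\,\ell\,U(x/\ell-i),\\
 f_\ell(x)&=G[u_\ell](x)=\sum_iG[v_0](\ell i)\,f_0(x/\ell-i),
\end{align*}
where we sum over those $i\in\Z^n$ for which $\ell(i+Q)\subset S_1$.
Extend these functions by scaling to smooth elements of $\mathcal X$ and $\mathcal Y$.
As $\ell\to0$, we have $u_\ell\to0$ in $\mathcal C$ and $f_\ell\to G[v_0]$ weakly in $\mathcal Y$.

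Let $z_\ell=L^{-1}(f_\ell-G[v_0])$. Then $z_\ell\to0$ weakly in $\mathcal X$ and strongly in
$\mathcal C$. Since
\[
 |G[v_0+z_\ell]-f_\ell|\le C|\nabla z_\ell|(|\nabla z_\ell|+|D^2z_\ell|)\quad\text{in }S_1,
\]
we see that $G[v_0+z_\ell]-f_\ell\to0$ strongly in $\mathcal Y$.
Up to an error tending to zero in operator norm, the derivative of $G$ at $v_0+z_\ell$ is
$L(I+T_\ell)$, where
\[
 T_\ell w=L^{-1}\bigl(a_{ij,l}(\nabla v_0)\,\bdy_i\bdy_jz_\ell\,\bdy_lw\bigr).
\]

The operators $T_\ell:\mathcal C\to\mathcal X$ are uniformly bounded.
Moreover, $\|T_\ell\|_{\mathcal X\to\mathcal C}\to0$.
Indeed, if $w_\ell$ is bounded in $\mathcal X$, then along a subsequence $\nabla w_\ell$ converges
uniformly in $S_1$. As $D^2z_\ell\to0$ weakly, $T_\ell w_\ell\to0$ weakly in $\mathcal X$, and hence strongly in
$\mathcal C$, along this subsequence.
It follows that $\|T_\ell^2\|_{\mathcal X\to\mathcal X}\to0$, so that
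$(I+T_\ell)^{-1}=(I-T_\ell)(I-T_\ell^2)^{-1}$ is uniformly bounded for small $\ell$.

The inverse function theorem now applies at $v_0+z_\ell$ with constants independent of $\ell$.
For small $\ell$ it gives $v_\ell\in\mathcal X$ such that $G[v_\ell]=f_\ell$, and $v_\ell\to v_0$ in $\mathcal C$.
Fix $\ell$ so small that, outside the origin, both $v_\ell$ and $v_\ell-u_\ell$ are positive and have
positive radial derivatives.
By Schauder theory, $v_\ell$ is smooth outside the origin.
By self-similarity, $u_\ell$, $v_\ell$ and $f_\ell$ extend to functions in $C^k(\R^n)$ which vanish at
the origin together with their derivatives up to order $k$.
The theorem follows with
\[
 u=u_\ell,\quad v=v_\ell-1,\quad f=f_\ell\quad\text{and}\quad D=\{x:v_\ell(x)-u_\ell(x)<1\}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} {\sc Armstrong, S. N., Sirakov, B.} and {\sc Smart, C. K.},
Fundamental solutions of homogeneous fully nonlinear elliptic equations,
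\emph{Comm. Pure Appl. Math.} {\bf 64} (2011), 737--777.

\bibitem{AS} {\sc Armstrong, S. N.} and {\sc Smart, C. K.},
A finite difference approach to the infinity Laplace equation and tug-of-war games,
\emph{Trans. Amer. Math. Soc.} {\bf 364} (2012), 595--636.

\bibitem{APR} {\sc Attouchi, A., Parviainen, M.} and {\sc Ruosteenoja, E.},
$C^{1,\alpha}$ regularity for the normalized $p$-Poisson problem,
\emph{J. Math. Pures Appl.} {\bf 108} (2017), 553--591.

\bibitem{BD1} {\sc Birindelli, I.} and {\sc Demengel, F.},
Comparison principle and Liouville type results for singular fully nonlinear operators,
\emph{Ann. Fac. Sci. Toulouse Math.} {\bf 13} (2004), 261--287.

\bibitem{BD2} {\sc Birindelli, I.} and {\sc Demengel, F.},
Eigenvalue, maximum principle and regularity for fully non linear homogeneous operators,
\emph{Commun. Pure Appl. Anal.} {\bf 6} (2007), 335--366.

\bibitem{BBP} {\sc Bj\"orn, A., Bj\"orn, J.} and {\sc Parviainen, M.},
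The tusk condition and Petrovski\u\i\ criterion for the normalized $p$-parabolic equation,
arXiv:1712.06807.

\bibitem{CC} {\sc Caffarelli, L. A.} and {\sc Cabr\'e, X.},
\emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., Providence, RI, 1995.

\bibitem{CIL} {\sc Crandall, M. G., Ishii, H.} and {\sc Lions, P.-L.},
User's guide to viscosity solutions of second order partial differential equations,
\emph{Bull. Amer. Math. Soc.} {\bf 27} (1992), 1--67.

\bibitem{CKLS} {\sc Crandall, M. G., Kocan, M., Lions, P.-L.} and {\sc \'Swi\c{e}ch, A.},
Existence results for boundary problems for uniformly elliptic and parabolic fully nonlinear equations,
\emph{Electron. J. Differential Equations} {\bf 1999} (1999), No. 24.

\bibitem{EK} {\sc Effros, E. G.} and {\sc Kazdan, J. L.},
On the Dirichlet problem for the heat equation,
\emph{Indiana Univ. Math. J.} {\bf 20} (1970/71), 683--693.

\bibitem{Evans} {\sc Evans, L. C.},
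The perturbed test function method for viscosity solutions of nonlinear PDE,
\emph{Proc. Roy. Soc. Edinburgh Sect. A} {\bf 111} (1989), 359--375.

\bibitem{IS1} {\sc Imbert, C.} and {\sc Silvestre, L.},
$C^{1,\alpha}$ regularity of solutions of some degenerate fully non-linear elliptic equations,
\emph{Adv. Math.} {\bf 233} (2013), 196--206.

\bibitem{IS2} {\sc Imbert, C.} and {\sc Silvestre, L.},
Estimates on elliptic equations that hold only where the gradient is large,
\emph{J. Eur. Math. Soc.} {\bf 18} (2016), 1321--1338.

\bibitem{JJ} {\sc Julin, V.} and {\sc Juutinen, P.},
A new proof for the equivalence of weak and viscosity solutions for the $p$-Laplace equation,
\emph{Comm. Partial Differential Equations} {\bf 37} (2012), 934--946.

\bibitem{JLM} {\sc Juutinen, P., Lindqvist, P.} and {\sc Manfredi, J. J.},
On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation,
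\emph{SIAM J. Math. Anal.} {\bf 33} (2001), 699--717.

\bibitem{KMP} {\sc Kawohl, B., Manfredi, J. J.} and {\sc Parviainen, M.},
Solutions of nonlinear PDEs in the sense of averages,
\emph{J. Math. Pures Appl.} {\bf 97} (2012), 173--188.

\bibitem{Nad} {\sc Nadirashvili, N.},
Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators,
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} {\bf 24} (1997), 537--549.

\bibitem{OS} {\sc Ohnuma, M.} and {\sc Sato, K.},
Singular degenerate parabolic equations with applications to the $p$-Laplace diffusion equation,
\emph{Comm. Partial Differential Equations} {\bf 22} (1997), 381--411.

\bibitem{PSSW} {\sc Peres, Y., Schramm, O., Sheffield, S.} and {\sc Wilson, D. B.},
Tug-of-war and the infinity Laplacian,
\emph{J. Amer. Math. Soc.} {\bf 22} (2009), 167--210.

\bibitem{PS} {\sc Peres, Y.} and {\sc Sheffield, S.},
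Tug-of-war with noise: a game-theoretic view of the $p$-Laplacian,
\emph{Duke Math. J.} {\bf 145} (2008), 91--120.

\end{thebibliography}

\end{document}
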